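\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Total curvature up to dimension seven]{The total curvature inequality in Cartan-Hadamard manifolds of dimension at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the total Gauss-Kronecker curvature of a closed convex hypersurface in a Cartan-Hadamard manifold of dimension $n\leq 7$ is at least the volume of the unit sphere in $\R^n$. More generally, the Chern-Lashof inequality holds in these spaces in every codimension. This solves a problem of Willmore-Saleemi and Gromov in dimensions $4$ through $7$, and extends to these dimensions the characterization of strictly convex surfaces with total curvature $4\pi$. The proof evaluates the Mathai-Quillen form on the gradient of a convex function, which solves an obstacle problem selected by a fixed point argument.
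\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a \emph{Cartan-Hadamard} $n$-manifold, that is, a smooth complete simply connected Riemannian manifold whose sectional curvature $K$ is nonpositive. A hypersurface $\Gamma\subset M$ is \emph{convex} if it bounds a compact convex domain. A problem going back to Willmore and Saleemi \cite{WS} and Gromov \cite[p.~66]{BGS} asks whether its \emph{total Gauss-Kronecker curvature} $\G(\Gamma):=\int_\Gamma\det\II$ is at least the volume $|\Sp^{n-1}|$ of the unit sphere. For $n\leq3$ this follows from the Gauss-Bonnet theorem, and the case of equality for $n=3$ is treated in \cite{SS,GS23,GHRS}. For $n\geq4$ the inequality has appeared only under further hypotheses: in hyperbolic space \cite{Bo}, when $K$ is constant near $\Gamma$ \cite{GSt}, when $M$ has nullity at least $n-3$ \cite{Gh1}, or when $K$ is suitably pinched \cite{Gh2}.

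We prove the inequality for all $n\leq7$, in a form which does not require convexity. For a normal vector $\xi$ of a submanifold $\Sigma$, let $\II_\xi(X,Y):=-\langle\nabla_XY,\xi\rangle$. Let $\det_+$ be the determinant on positive semidefinite forms and zero on all others, and let $\G_+(\Sigma)$ be the integral of $\det_+\II_\xi$ over the unit normal bundle of $\Sigma$.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a closed $\C^2$ manifold of positive dimension immersed in a Cartan-Hadamard manifold of dimension $n\leq7$. Then
$$\G_+(\Sigma)\geq|\Sp^{n-1}|.$$
\end{theorem}

Since $\II_{-\xi}=-\II_\xi$, the integral of $|\det\II_\xi|$ over the unit normal bundle is then at least $2|\Sp^{n-1}|$. In $\R^n$ this is the inequality of Chern and Lashof \cite{CL}. We also obtain the following extension of the case $a=0$ of \cite[Cor.~1.2]{GS23}. Here \emph{strictly convex} means that $\II$ is positive definite.

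\begin{corollary}
Let $\Gamma$ be a $\C^2$ convex hypersurface in a Cartan-Hadamard manifold of dimension $2\leq n\leq7$. Then
\begin{equation}\label{eq:G}
\G(\Gamma)\geq|\Sp^{n-1}|.
\end{equation}
If $\Gamma$ is smooth and strictly convex, equality holds only when the domain bounded by $\Gamma$ is isometric to a convex domain in $\R^n$.
\end{corollary}

\begin{proof}
Convexity gives $\G(\Gamma)=\G_+(\Gamma)$, and so \eqref{eq:G}. Suppose that equality holds and $\Gamma$ is smooth and strictly convex. Let $\Gamma_t$ be its parallel hypersurfaces, with outward normal $\nu$, principal curvatures $\kappa_i$, and principal directions $e_i$. For $t\leq0$ near $0$ they are strictly convex, and by Riccati's equation
$$
\frac{d}{dt}\G(\Gamma_t)=-\int_{\Gamma_t}\sum_iK(\nu,e_i)\prod_{l\neq i}\kappa_l\geq0.
$$
So \eqref{eq:G} forces $K(\nu,e_i)=0$ on an inner collar of $\Gamma$. Since $K\leq0$, this gives $R(X,\nu)\nu=0$, and then $R(\nu,X)X=0$, for all $X$. Thus $R(\nu,\cdot)=0$ by the Bianchi identity. The metric of the collar is therefore $dt^2+\langle P_t\,\cdot,P_t\,\cdot\rangle$, where $P_t:=I+t\nabla\nu$ acts on $T\Gamma$. Use the same formula for all $t\geq0$ to extend the domain bounded by $\Gamma$ to a complete simply connected manifold $\ol M$.

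The map $X+c\,\partial_t\mapsto P_tX+c\,\nu$ identifies the tangent bundle of the new end isometrically with the pullback of $TM|_\Gamma$. The pullback connection is torsion free because $R(\cdot,\cdot)\nu=0$. So the curvature tensor of the end annihilates $\partial_t$, and $\ol R(X,Y,Z,W)=R(X,Y,P_tZ,P_tW)$ on $T\Gamma$. By the symmetry of $\ol R$, the operator induced by $R$ on $\Lambda^2T\Gamma$ commutes with $\Lambda^2P_t$, and hence with $\Lambda^2P_t^{1/2}$. Thus $\ol R$ is the pullback of $R$ by $P_t^{1/2}$, and $\ol M$ is a Cartan-Hadamard manifold. For balls $B_r$ about any point of $\ol M$, the ratio $|B_r|/r^n$ is nondecreasing, and tends to $\G(\Gamma)/n=|\Sp^{n-1}|/n$ as $r\to\infty$. So it is constant, and $\ol M$ is flat.
\end{proof}

The last step is the volume argument used in the gap theorems of Greene and Wu \cite{GW}. Much of the interest in \eqref{eq:G} came from the fact that it implies the Euclidean isoperimetric inequality in $M$ \cite{Kl,GS22}. That inequality has recently been proved by other methods \cite{CGW,OAI}. The approach closest to the present one is that of Ghomi \cite{Gh1,Gh2}, who expands the Chern-Gauss-Bonnet formula of $\Gamma$ in powers of the curvature of $M$. The linear term has a favorable sign, and his hypotheses control the others. Here we apply a formula of this kind to an auxiliary convex function instead of $\Gamma$. Its Hessian is large enough for the linear term to dominate those of higher order, and small enough for the linear term to absorb the Monge-Amp\`ere term as well, except on $\Sigma$. These two demands can be met at once when $n\leq7$; see Note~\ref{note:seven}.

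\section{Proof of Theorem \ref{thm:main}}

The proof has six parts. Part I contains the pointwise curvature estimates. In Part II we extend the Chern-Gauss-Bonnet integrands to nonsmooth convex functions, and determine how they are distributed on each subdifferential. Part III establishes an inequality for these distributions. In Part IV we use it to assign to each convex function a threshold for the size of the Hessian. In Part V we find a convex function which solves the obstacle problem given by its own threshold, and in Part VI we integrate over its gradient graph.

In polar coordinates we see that $\G_+(\Sigma)/|\Sp^{n-1}|$ is the integral of $(2\pi)^{-n/2}e^{-|\xi|^2/2}\det_+\II_\xi$ over the normal bundle. This does not change when $M$ is replaced by $M\times\R$. So we assume that $n=7$. Fix $o\in\Sigma$, let $d_o$, $d_\Sigma$ be the distances from $o$ and $\Sigma$, and set $B_r:=\{d_o<r\}$. Since $d_o^2$ is strictly convex, multiplying the metric by $\exp(td_o^2)$, $t>0$, yields a complete metric of negative curvature. Furthermore $\G_+(\Sigma)$ is continuous in $t$, and is scale invariant. Thus we also assume that $K<0$ and $\Sigma\subset B_1$.

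\subsection*{(Part I)}
Let $S$ be an algebraic curvature tensor on $\R^q$, with sectional curvatures $S_{abab}$. For a set $I$ of $2i$ indices put
$$
\Pf(S_I):=\frac1{4^i\,i!}\sum_{a,b}\operatorname{sgn}(a)\operatorname{sgn}(b)\,S_{a_1a_2b_1b_2}\cdots S_{a_{2i-1}a_{2i}b_{2i-1}b_{2i}},
$$
where $a$, $b$ range over the orderings of $I$. The Lipschitz-Killing curvatures $L_i:=\sum_{|I|=2i}\Pf(S_I)$, with $L_0:=1$, are orthogonal invariants. By a theorem of Milnor \cite{Ch}, if the sectional curvatures of all planes are nonnegative (positive), then so is $\Pf(S_I)$ for $|I|=4$. This fails for $|I|=6$ \cite{Ge}. When $L_2>0$ we set
$$
\alpha:=L_1/L_2^{1/2},\qquad\beta:=\max\{-L_3,0\}/L_2^{3/2}.
$$

\begin{lemma}\label{lem:alg}
Let $k_0:=1$, $k_1:=\sqrt{9/5}$, $k_2:=\sqrt2$, $k_3:=\sqrt{12/5}$. If $q=7-j$, $0\leq j\leq3$, $S$ has nonnegative sectional curvature, and $L_2>0$, then $\alpha-\frac58\beta\geq k_j$.
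\end{lemma}

\begin{proof}
Let $\rho$ be the Ricci tensor of $S$, and $s=2L_1$ its trace. Note that $0\leq\rho\leq L_1$. Let $v$ be a standard Gaussian vector, and $J_{ab}:=\sum S_{acbd}v_cv_d$ be its Jacobi operator, with eigenvalues $\mu_a\geq0$. If $S'$ is another algebraic curvature tensor, Wick's formula and the Bianchi identity give
\begin{equation}\label{eq:wick}
\E\tr(JJ')=\langle\rho,\rho'\rangle+\tfrac32\langle S,S'\rangle.
\end{equation}
Since $\tr J=\rho(v,v)$, we obtain $D:=\E\sum_{a\neq b}\mu_a\mu_b=s^2+|\rho|^2-\frac32|S|^2$. As $8L_2=s^2-4|\rho|^2+|S|^2$, it follows that
\begin{equation}\label{eq:L2}
12L_2=10L_1^2-5|\rho|^2-D.
\end{equation}
Here $D\geq0$ and $|\rho|^2\geq4L_1^2/q$. So $\alpha^2\geq6q/(5q-10)$. This settles the cases $q=4$, $5$, where $L_3=0$.

Let $q=6$, and let $S'$ be the double dual of $S\wedge S$, normalized so that its sectional curvature on a plane is the Pfaffian of $S$ on the orthogonal complement. Then $J'\geq0$, $\rho'\geq0$, $\tr\rho'=2L_2$, and $\langle S,S'\rangle=12L_3$. So \eqref{eq:wick} yields
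\begin{equation}\label{eq:crude}
L_3\geq-L_1L_2/9.
\end{equation}
For $q=7$, summing \eqref{eq:crude} over the coordinate hyperplanes gives $L_3\geq-L_1L_2/3$. Thus $\alpha-\frac58\beta\geq\frac{19}{24}\sqrt{42/25}>1$, as desired. For $q=6$, \eqref{eq:crude} gives $\alpha-\frac58\beta\geq\frac{67}{72}\alpha$. So it remains to show that $L_3\geq0$ when $q=6$ and $\alpha\leq\frac{72}{67}k_1$.

Consider the full contractions $P:=S_{acbd}\rho_{ab}\rho_{cd}$, $Q:=\rho_{ab}S_{acde}S_{bcde}$, $U:=S_{abcd}S_{cdef}S_{efab}$, and $V:=S_{acbd}S_{cedf}S_{eafb}$. The classical expansion of the Euler integrand in dimension $6$, cf.\ \cite{Sa}, is
$$
48L_3=s^3-12s|\rho|^2+3s|S|^2+16\tr\rho^3+24P-24Q+4U-8V.
$$
Taking components in an eigenbasis of $J$, we also have by Wick's formula
\begin{align*}
D_1&:=\E\Big(\tr J\sum_{a\neq b}\mu_a\mu_b\Big)=s^3+5s|\rho|^2-\tfrac32s|S|^2+8\tr\rho^3-4P-6Q,\\
D_2&:=\E\sum_{a\neq b}\rho_{aa}\mu_a\mu_b=s|\rho|^2-\tr\rho^3+2P-\tfrac32Q,\\
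D_3&:=\E\sum_{a\neq b}S_{abab}\mu_a\mu_b=P-\tfrac14U+2V,\\
D_4&:=\E\big((\tr J)^3-\tr J^3\big)=s^3+6s|\rho|^2+7\tr\rho^3-\tfrac92Q-\tfrac72U+V.
\end{align*}
Comparing coefficients shows that
$$
1296L_3=105\big(s^3-6s|\rho|^2+8\tr\rho^3\big)-76sD+22D_1+416D_2-96D_3-24D_4.
$$
Normalize $s=6$, and set $e:=|\rho-I|$. The eigenvalues of $\rho-I$ are at least $-1$, so the expression in parentheses is at least $48-20e^2$. Since $\mu_a\geq0$ and $S_{abab}\leq\rho_{aa}$, we have $D_4\leq\frac32D_1$ and $D_3\leq D_2$. Since $\tr J\leq(1+e)|v|^2$ and $\sum_{a\neq b}\mu_a\mu_b$ is homogeneous of degree $4$ in $v\in\R^6$, we have $D_1\leq10(1+e)D$. Finally $D_2\geq(1-e/\sqrt2)D$, because $\rho_{aa}+\rho_{bb}\geq2-\sqrt2e$. Hence
$$
1296L_3\geq5040-420(5e^2+D)-370\,eD.
$$
By \eqref{eq:L2}, $5e^2+D=60(1-k_1^2/\alpha^2)\leq8.1$. So $eD\leq e(8.1-5e^2)\leq4$, and $1296L_3\geq158$.
\end{proof}

From now on $S$ is the negative of the curvature tensor of $M$, so its sectional curvatures are positive. For a positive definite form $N$ on $T_xM$, let $L_i$, $\alpha$, $\beta$ be the above invariants of the covariant tensor $S$ \emph{with respect to the inner product $N$}. Let $\lambda_1\leq\dots\leq\lambda_7$ be the eigenvalues of $N$, and $\sigma_m$ their elementary symmetric functions. Set
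$$
F(N):=L_2^{-1/4},\qquad A_i(N):=L_i\det N=\sum_{|I|=2i}\Pf(S_I)\prod_{a\notin I}\lambda_a,
$$
where the last expression refers to an orthonormal eigenbasis of $N$. Then
\begin{equation}\label{eq:A}
A_0=F^4A_2,\qquad A_1=\alpha F^2A_2,\qquad\max\{-A_3,0\}=\beta F^{-2}A_2.
\end{equation}
Any two positive definite forms are diagonal in a common basis. In that basis $F=(\sum_{|I|=4}\Pf(S_I)G_I^{-4})^{-1/4}$, where $G_I$ is the geometric mean of the diagonal entries indexed by $I$, and $\Pf(S_I)>0$. So $F$ is concave, nondecreasing, and homogeneous of degree one. In the same way $A_2$ is nondecreasing.

\begin{lemma}\label{lem:gap}
Over $\ol B_2$, $\beta$ is bounded by a constant $b$. Given $j\in\{1,2,3\}$ and $\gamma>0$, there is a constant $C_\gamma$ such that each $N>0$ over $\ol B_2$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\alpha-\frac58\beta\geq k_j-\gamma$, and also $\beta\leq\gamma$ if $j\geq2$;
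\item[(ii)] $A_2\leq\gamma A_0+C_\gamma\sigma_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, $L_1$ and $L_2$ are comparable to $(\lambda_1\lambda_2)^{-1}$ and $(\lambda_1\cdots\lambda_4)^{-1}$, while $|L_3|\leq C(\lambda_1\cdots\lambda_6)^{-1}$. So $\beta\leq C\sqrt{\lambda_1/\lambda_6}$ and $\alpha\geq C^{-1}\sqrt{\lambda_4/\lambda_1}$. We claim that (i) holds when $\lambda_{8-j}/\lambda_1$ is large. Take a sequence with $\lambda_1=1$ and $\lambda_{8-j}\to\infty$. Then $\beta\to0$ if $j\geq2$. If $\lambda_4\to\infty$, then $\alpha\to\infty$. If $\lambda_4$ stays bounded, then $S_{abcd}/\sqrt{\lambda_a\lambda_b\lambda_c\lambda_d}$ subconverges to a tensor on $\R^{7-j}$ to which Lemma~\ref{lem:alg} applies. This proves the claim.

Now suppose that $\lambda_{8-j}/\lambda_1$ is bounded, and note that $A_2\leq C\lambda_5\lambda_6\lambda_7$. If $\lambda_1$ is large, then $A_2\leq\gamma A_0$. Otherwise $\lambda_{8-j}$ is bounded, and $A_2\leq C_\gamma\sigma_{j-1}$.
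\end{proof}

\subsection*{(Part II)}
Identify $TM$ with $T^*M$. In a positive orthonormal coframe $e^a$, let $D\xi_a$ be the covariant differentials of the fiber coordinates, and $S_{ab}:=\frac12\sum S_{abcd}\,e^c\wedge e^d$. Chern's forms
$$
\omega_{A_i}:=\frac1{2^i\,i!\,(7-2i)!}\sum_a\operatorname{sgn}(a)\,S_{a_1a_2}\wedge\dots\wedge S_{a_{2i-1}a_{2i}}\wedge D\xi_{a_{2i+1}}\wedge\dots\wedge D\xi_{a_7}
$$
pull back under $du$ to $A_i(\nabla^2u)\,d\mathrm{vol}$, for any smooth function $u$. There are similar forms $\omega_{\sigma_m}$, built from $m$ factors $D\xi_a$ and $7-m$ factors $e^a$. We now use normal coordinates at $o$, so that $T^*M=\R^7\times\R^7$ and $D\xi_a=d\xi_a-\sum\Gamma^c_{ab}\xi_c\,dx^b$. If $A$ is one of the polynomials $A_i$, $\sigma_m$, and has degree $m$, then $\omega_A$ has total degree $m$ in $(\xi,d\xi)$.

A convex function $u$ on $M$ is locally Lipschitz, and $(\partial_{ab}u-\sum\Gamma^c_{ab}\partial_cu)\geq0$ as distributions \cite{Ba}. So $u$ is locally semiconvex in coordinates. Furthermore, if $\varphi$ is a smooth probability density with compact support, and $C$ is large, then the smooth functions
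\begin{equation}\label{eq:moll}
x\mapsto\int u(x+z/k)\varphi(z)\,dz+\frac Ck\,d_o^2(x)
\end{equation}
have positive definite Hessian on $B_5$ and converge uniformly to $u$ there as $k\to\infty$.

Let $u$ be any Lipschitz semiconvex function on $\ol B_4$, let $\partial u(x)$ be its subdifferential, and $\Lambda_u$ be the graph of $\partial u$. We integrate over $\Lambda_u$ in the standard way \cite{Fu,AA}. For large $c$, the Legendre transform $h$ of $u+c|x|^2/2$ has a $1$-Lipschitz gradient, and
\begin{equation}\label{eq:minty}
G_u(\zeta):=\big(Dh(\zeta),\,\zeta-c\,Dh(\zeta)\big)
\end{equation}
gives a bi-Lipschitz parametrization of $\Lambda_u$ over $B_4$. Define a measure on $T^*B_4$ by $\int f\,d\mu^A_u:=\int G_u^*(f\omega_A)$. For smooth $u$ this integral is $\int f(du)A(\nabla^2u)$. Suppose that $u_k\to u$ uniformly, with uniform Lipschitz and semiconvexity bounds; these bounds are automatic for convex functions which converge uniformly on $B_5$. Then $G_{u_k}\to G_u$ locally uniformly with bounded derivatives. By the weak continuity of Jacobian minors, $\mu^A_{u_k}\to\mu^A_u$ weakly, with uniformly bounded total variation. In particular $\mu^A_u$ does not depend on $c$, and is nonnegative when $u$ is convex on $M$ and $A\neq A_3$. Note also that $\mu^A_u=\mu^A_v$ on $\Lambda_u\cap\Lambda_v$, since $DG_u=DG_v$ almost everywhere on $\{G_u=G_v\}$.

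We say that a measure is \emph{$m$-admissible} if it has a density $w\geq0$ with respect to Lebesgue measure on a compact convex set $\Phi$ of dimension $j\leq m$, where $w$ is a polynomial of degree at most $m-j$, and
\begin{equation}\label{eq:mcp}
w\big(p+r(\xi-p)\big)\geq r^{m-j}w(\xi)\qquad\text{for all }p,\xi\in\Phi,\ 0<r\leq1.
\end{equation}
For $j=0$ this means a point mass. The next lemma is related to work of Caravenna and Daneri \cite{CD} on the faces of convex functions.

\begin{lemma}\label{lem:fiber}
Let $\psi$ be convex on $M$, and either $A=\sigma_m$, or $A=A_2$ and $m=3$. Let $\bar\mu$ be the projection of $\mu:=\mu^A_\psi$ to $B_4$, and $\mu_x$ the conditional probability measures on the fibers. Then, for $\bar\mu$-almost every $x$, $\mu_x$ is $m$-admissible with $\Phi=\partial\psi(x)$.
\end{lemma}

\begin{proof}
Let $v_k$ be the approximations \eqref{eq:moll} of $\psi$. At each $x$, $k(\psi(x+z/k)-\psi(x))$ converges locally uniformly to the support function $H_x(z)$ of $\partial\psi(x)$. So $dv_k(x)\to p(x):=\int\varphi\,DH_x$. As $\varphi$ ranges over a countable family which is $L^1$-dense in the probability densities, the points $p(x)$ form a dense subset of $\partial\psi(x)$. Indeed their closure is convex, and contains every gradient of $H_x$. Since $A$ is nondecreasing,
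$$
A\big(\nabla^2((1-r)v_k+rv_l)\big)\geq r^mA(\nabla^2v_l).
$$
Multiply by $f((1-r)dv_k+r\,dv_l)$, where $f\geq0$ is continuous with compact support, and integrate. Letting $l\to\infty$ and then $k\to\infty$, we obtain
$$
\int f\,d\mu\geq r^m\int f\big(x,(1-r)p(x)+r\xi\big)\,d\mu.
$$
So, for almost every $x$, $\mu_x$ dominates $r^m$ times its image under the homothety of ratio $r$ about $p$. This holds first for a countable dense set of $(p,r)\in\Phi\times(0,1]$, and then for all of them. Thus every ball of radius $r\operatorname{diam}\Phi$ centered in $\Phi$ has measure at least $r^m$, which yields $j\leq m$. Furthermore the relative boundary of $\Phi$ has measure zero, since its images under homotheties about a relative interior point are disjoint. It remains to show that, for $j\geq1$, $\mu_x$ has a polynomial density of degree at most $m-j$ in the relative interior of $\Phi$; then \eqref{eq:mcp} follows as well.

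Choose $c$ so that $\tilde\psi:=\psi+c|x|^2/2$ is convex on $\ol B_5$ in the Euclidean sense, and put $\zeta:=\xi+cx$. Select $j$ of the coordinates, and write $x=(x',x'')$, $\zeta=(\zeta',\zeta'')$ accordingly. Let $\Delta\subset\R^j$ be an open simplex with rational vertices $t_0,\dots,t_j$. Let $E$ be the set of $x\in B_4$ such that $\partial\tilde\psi(x)$ has dimension $j$ and its projection to $\R^j$ contains $\ol\Delta$. Define convex functions
$$
g_l(x''):=\min_{(x',x'')\in\ol B_5}\big(\tilde\psi(x',x'')-t_l\cdot x'\big),\qquad\hat\psi(x):=\max_l\big(t_l\cdot x'+g_l(x'')\big).
$$
Then $\hat\psi\leq\tilde\psi$. At $x\in E$ all the functions in the maximum equal $\tilde\psi(x)$, and $\partial\hat\psi(x)$ is exactly the part of $\partial\tilde\psi(x)$ over $\ol\Delta$. So $\mu$ agrees with the measure $\hat\mu$ of $\hat\psi-c|x|^2/2$ on $\{x\in E,\ \zeta'\in\Delta\}$.

Suppose for the moment that the $g_l$ are smooth. Then the part of the graph of $\partial\hat\psi$ with $\zeta'\in\Delta$ is parametrized by $(t,x'')$, where $\zeta'=t$, $x'$ is a smooth function of $x''$ alone, and $\zeta''$ is affine in $t$. In the pullback of $\omega_A$, the $j$ factors $dt$ must come from $d\zeta$. So its coefficient is a polynomial of degree at most $m-j$ in $t$. Thus $\int\eta(x)\chi(\zeta')\,d\hat\mu=0$ for all $\eta\in\C_c(B_4)$, and all $\chi\in\C_c(\Delta)$ orthogonal to these polynomials. By weak continuity this persists when the $g_l$ are not smooth. Hence $\int\chi(\zeta')\,d\mu_x=0$ for almost every $x\in E$ and all such $\chi$. Since there are countably many choices of coordinates and of $\Delta$, $\mu_x$ has a polynomial density of degree at most $m-j$ near each relative interior point of $\Phi$, which completes the proof.
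\end{proof}

\subsection*{(Part III)}
On a Euclidean space let $y(\xi):=(1-|\xi|^2)/2$, and $B:=\{y\geq0\}$ be the unit ball. Let $\mu$ be a nonzero $3$-admissible measure whose support $\Phi$ meets the interior of $B$. We write $\int\delta(y)f\,d\mu$ for the integral of $fw/|\nabla y|$ over $\Phi\cap\partial B$, where the gradient is taken in the affine span of $\Phi$. Let $p$ be the point of $\Phi$ nearest to the origin, and $T:=\sqrt{1-|p|^2}$. Write the points of $\Phi$ as $\xi=p+r(\omega-p)$, with $\omega\in\partial B$, and set $z:=p\cdot(\omega-p)/T^2$. Then $z\geq0$ by the choice of $p$, and $|\omega-p|^2=T^2(1-2z)$. So
\begin{equation}\label{eq:ray}
0\leq z\leq\frac12,\qquad\frac y{T^2}=\frac{1-r^2}2-zr(1-r).
\end{equation}

\begin{lemma}\label{lem:face}
Let $j:=\dim\Phi$. There is an affine function $\ell$, with $\ell<16T$ on $\Phi$ and $\ell\geq T/16$ on $\Phi\cap B$, such that
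\begin{equation}\label{eq:face}
\int\delta(y)\,\ell^4\,d\mu+\int_B(y-k_j\ell^2)\,d\mu\leq0.
\end{equation}
If $j\leq1$, then also $\ell^4\geq\frac45y^2$ on $\Phi\cap B$.
\end{lemma}

\begin{proof}
The affine span of $\Phi$ meets $B$ in a ball of some radius $T_0$. If we rescale it to the unit ball, and divide $\ell$ and $T$ by $T_0$, then each term in \eqref{eq:face} is divided by $T_0^2$. So we may assume that the ambient space is $\R^j$. If $\Phi$ lies in the interior of $B$, in particular if $j=0$, take $\ell:=T$.

\emph{The case $j=1$.} Suppose that $[-1,1]\subset\Phi$. Write $w=c_0(1+\xi)^2+c_1(1-\xi^2)+c_2(1-\xi)^2$. By \eqref{eq:mcp}, $w/(1+\xi)^2$ is nonincreasing on $(-1,1]$, so $c_1\geq0$. Take $\ell:=5^{-1/4}$. Then the left side of \eqref{eq:face} equals $-4c_1/15$. Otherwise we may assume that $\Phi$ contains $1$ and has left endpoint $1-a$, where $0<a<2$. Then $a/2\leq T^2\leq2a$. Write $\xi=1-a+at$, and take $\ell:=\sqrt a\,(11-10t)$. For $0\leq t\leq1$ we have $y\leq a\leq\ell^2$, and $w\geq t^2w(1)$ by \eqref{eq:mcp}. Since $k_1>4/3$,
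$$
\int_B(k_1\ell^2-y)\,d\mu\geq\frac{100}3a^2w(1)\int_0^1t^2(1-t)^2dt\geq a^2w(1)=\int\delta(y)\,\ell^4d\mu.
$$

\emph{The case $j=2$.} Here $w$ is affine. Let $q$ maximize $wy^{5/2}$ on $\Phi\cap B$, and set $T_q:=\sqrt{1-|q|^2}$, $\ell_0:=(1-q\cdot\xi)/T_q$, and $\ell:=8^{-1/4}\ell_0$. The function $W:=w\ell_0^5$ is log-concave on $\Phi\cap B$, and has the same logarithmic derivative at $q$ as $wy^{5/2}$. So $W$, extended by zero outside $\Phi$, is nonincreasing in $B$ along rays from $q$. The first order condition at $q$ reads $w/w(q)+5\ell_0/T_q\leq6$ on $\Phi$, so $\ell_0\leq\frac65T_q$ there. On $B$ we have $\ell_0\geq T_q/2$ and $\ell_0^2\geq2y$. In particular $T_q\leq T\leq\frac65T_q$, which gives the bounds for $\ell$.

A projective automorphism $\xi\mapsto\zeta$ of $B$ which sends $q$ to the origin satisfies $y(\xi)=\ell_0^2\,y(\zeta)$ and $d\xi=\ell_0^3\,d\zeta$. Since $k_2\ell^2=\ell_0^2/2$, the left side of \eqref{eq:face} becomes, in polar coordinates for $\zeta$,
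$$
\int_{\Sp^1}\Big(\frac18W(\omega)-\frac12\int_0^1t^3\,W(t\omega)\,dt\Big)d\omega\leq0.
$$

\emph{The case $j=3$.} Here we may take $w=1$. In the coordinates of \eqref{eq:ray}, $d\xi=r^2dr\,d\nu$ with $d\nu:=T^2(1-z)\,d\omega$, and $\Phi\cap B=\{r\leq R(\omega)\}$ with $R\leq1$. Let $V(t)$ be the volume of $\Phi\cap(p+t(B-p))$. By the Brunn-Minkowski inequality, $V^{1/3}$ is concave. So the left derivative $V'(1)=\nu\{R=1\}$ equals $3\tau V(1)$ for some $\tau\in[0,1]$, and $V(t)\leq(1-\tau(1-t))^3V(1)$. Hence
\begin{equation}\label{eq:BM}
\int_{\Phi\cap B}\frac{1-r^2}2\,d\xi=\int_0^1tV(t)\,dt\leq\Big(\frac12-\frac\tau2+\frac{\tau^2}4-\frac{\tau^3}{20}\Big)V(1).
\end{equation}
Set
$$
\kappa:=\min\Big\{\frac12,\frac2{5\tau}\Big\},\qquad a:=\frac{\kappa^2}{k_3^2}=\frac5{12}\kappa^2,\qquad\ell:=a^{1/4}\,T\Big(1-\frac{zr}2\Big).
$$
Since $zr=p\cdot(\xi-p)/T^2$, the function $\ell$ is affine, and it has the required bounds. In \eqref{eq:ray} write $\frac{1-r^2}2=\frac23\cdot\frac{1-r^2}2+\frac16-\frac{r^2}6$, and apply \eqref{eq:BM} to the first term. We find that the left side of \eqref{eq:face}, divided by $T^2$, is at most $XV(1)+\int Y\,d\nu$, where
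\begin{align*}
X&:=\frac12-\frac{13\tau}{30}+\frac{\tau^2}6-\frac{\tau^3}{30}-\kappa+\frac54\tau\kappa^2,\\
Y&:=\mathbf 1_{\{R=1\}}\Big(a\frac{(1-z/2)^4}{1-z}-a+\frac1{30}\Big)+R^5\Big(\frac z5-\frac{\kappa z^2}{20}-\frac1{30}\Big)-R^4\frac{(1-\kappa)z}4.
\end{align*}
If $\tau\leq4/5$, then $30X=\tau(5\tau-\tau^2-29/8)\leq0$. If $\tau\geq4/5$, then $30\tau X=-(1-\tau)^2(\tau^2-3\tau+6)\leq0$. Next put $Z:=(\frac\kappa4-\frac1{20})z-\frac\kappa{20}z^2$. Since $\kappa,z\leq1/2$, we have $Z\leq1/32$. So $Y\leq R^5(Z-1/30)\leq0$ where $R<1$. Where $R=1$,
$$
Y=z\Big[a\Big(-1+\frac z2+\frac{z^3}{16(1-z)}\Big)+\frac\kappa4-\frac1{20}-\frac{\kappa z}{20}\Big].
$$
The bracket is convex in $z$. Its values at $z=0$ and $z=1/2$ are
$$
-\frac5{12}\kappa^2+\frac14\kappa-\frac1{20}\qquad\text{and}\qquad-\frac{235}{768}\kappa^2+\frac9{40}\kappa-\frac1{20},
$$
which are negative, since both discriminants are. So again $Y\leq0$.
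\end{proof}

\subsection*{(Part IV)}
By Hessian comparison we may fix $a\geq2$ so large that $\ul u:=a(d_o^2-1)$ satisfies $F(\nabla^2\ul u)\geq17$ on $\ol B_3$. Set
$$
\ol u:=\max\{3a\,d_\Sigma,\,\ul u\},\qquad\K:=\{\psi\colon M\to\R\text{ convex}\mid\ul u\leq\psi\leq\ol u\}.
$$
Then $\ol u=3a\,d_\Sigma$ on $B_2$, and $\ol u=\ul u$ outside a compact set. So $\K$ is convex, and is compact in the uniform metric. If a convex function $u$ is within $1/2$ of an element of $\K$ on $B_5$, then comparing $u$ with $u(o)$ shows that
\begin{equation}\label{eq:radial}
\text{the radial slope of $u$ exceeds $2$ on }\ol B_2\setminus B_{1.9}.
\end{equation}

Fix a small $\epsilon>0$. In the rest of this part $C$ denotes constants independent of $\epsilon$ and of $\psi\in\K$. Let $f_0$ be a smooth function on $\R$, supported in $[-\epsilon^2,0]$, with $0\leq f_0\leq2\epsilon^{-2}$ and $\int f_0=1$. Set $f_{i+1}(y):=\int_{-\infty}^yf_i$. We regard these as functions on $TM$ through $y=(1-|\xi|^2)/2$. They vanish for $|\xi|\geq2$, and
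\begin{equation}\label{eq:f}
\mathbf 1_{\{y\geq0\}}\leq f_1\leq1,\qquad f_2\leq(y+\epsilon^2)_+,\qquad f_3\leq\tfrac12(y+\epsilon^2)_+^2.
\end{equation}
A \emph{threshold} is a continuous function $\theta\geq0$ on $TM$ which is convex on each fiber, is positive over $\ol B_2$, and vanishes over $M\setminus B_3$. For a smooth function $u$ with $\nabla^2u>0$ let
$$
\mathcal J(\theta,u):=\int_{B_2}\mathcal I\,A_2,\qquad\mathcal I:=f_0\theta^4-\alpha f_1\theta^2+f_2+\beta f_3\theta^{-2},
$$
where $f_i$, $\theta$ are evaluated at $du$, and $A_2$, $\alpha$, $\beta$ at $\nabla^2u$. Note that $\mathcal J$ is convex in $\theta^2$.

\begin{lemma}\label{lem:threshold}
For each $\psi\in\K$ there is a threshold $\theta$ such that every convex function $u$ which is sufficiently close to $\psi$, uniformly on $B_5$, has the following properties: $\theta<16$ on $\Lambda_u$, and $\mathcal J(\theta,u)\leq C\sqrt\epsilon$ if $u$ is smooth with $\nabla^2u>0$.
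\end{lemma}

\begin{proof}
Let $\mu:=\mu^{A_2}_\psi$, and $\bar\mu$, $\mu_x$ be as in Lemma~\ref{lem:fiber}. Then $\bar\mu(B_2)\leq C$. With $b$ as in Lemma~\ref{lem:gap}, put $b_0=b_1:=b$, $b_2=b_3:=0$, and
$$
I_j(\theta):=f_0\theta^4-k_jf_1\theta^2+f_2+b_j\big(f_3\theta^{-2}-\tfrac58f_1\theta^2\big)_+.
$$
We claim that, for almost every $x\in B_2$, there is an affine function $\ell$ on $T_xM$ such that $\ell<16$ on $\Phi:=\partial\psi(x)$, and
\begin{equation}\label{eq:Ij}
\int I_j\big(\max\{\ell,\epsilon^{3/4}\}\big)\,d\mu_x<C\sqrt\epsilon,\qquad j:=\dim\Phi.
\end{equation}
If $2y\leq\epsilon$ on $\Phi$, then $\ell=0$ will do, by \eqref{eq:f}. Otherwise $T^2>\epsilon$, and we take $\ell$ from Lemma~\ref{lem:face}. Along each ray in \eqref{eq:ray}, $-dy/dr$ is nondecreasing, and is at least $T^2/2$ at $r=1$. So the shell $-\epsilon^2\leq y\leq0$ lies within $1\leq r\leq1+2\epsilon$. There $\ell=(1+O(\epsilon))\ell(\omega)$. In particular $\ell\geq T/32>\epsilon^{3/4}$ at all points of $\Phi$ where $y\geq-\epsilon^2$. Furthermore $r^{j-1}w\leq r^2w(\omega)$ on the shell, by \eqref{eq:mcp}. Hence
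$$
\int f_0\,\ell^4d\mu_x\leq(1+C\epsilon)\int\delta(y)\,\ell^4d\mu_x,
$$
and the last integral is at most $C$ by \eqref{eq:face}. The last term of $I_j$ is at most $C\epsilon^2$, by \eqref{eq:f} and the final assertion of Lemma~\ref{lem:face}. So \eqref{eq:Ij} follows from \eqref{eq:face} and \eqref{eq:f}.

The conditions on $\ell$ are open, so we may take it to have rational coefficients in our coordinates. Given $\gamma>0$, we may therefore find finitely many disjoint compact sets $E_l\subset B_2$, with $\bar\mu(B_2\setminus\bigcup E_l)<\gamma$, on each of which $j$ has a constant value $j_l\leq3$ and a single function $\ell_l$ satisfies the claim. Since $\partial\psi$ is upper semicontinuous, $\ell_l<16$ on $\partial\psi(x)$ for $x$ near $E_l$. Let $\chi_l$ be cutoff functions, equal to $1$ on $E_l$, with disjoint supports in these neighborhoods. Let $\chi$ be a cutoff function supported in $B_3$ and equal to $1$ on $\ol B_2$. Then
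$$
\theta:=\chi\max\Big\{\sum\chi_l\ell_l,\ \epsilon^{3/4}\Big\}
$$
is a threshold with $\theta<16$ on $\Lambda_\psi$, and so on $\Lambda_u$ for all convex $u$ near $\psi$.

Now let $u\to\psi$ through smooth functions with $\nabla^2u>0$. Then $\epsilon^{3/4}\leq\theta(du)<16$ on $B_2$. So $\mathcal I\leq C_\epsilon$ and $|I_j|\leq C_\epsilon$, where $C_\epsilon$ does not depend on $\gamma$. By Lemmas~\ref{lem:alg} and \ref{lem:gap}, for each $j\in\{0,1,2,3\}$ we have
$$
\mathcal IA_2\leq I_j(\theta)A_2+C_\epsilon\big(\gamma A_2+\gamma A_0+C_\gamma\sigma_{j-1}\big)\quad\text{on }B_2,
$$
where $\sigma_{-1}:=0$. Let $\eta_l$ be cutoff functions, equal to $1$ on $E_l$, with disjoint supports in $B_2$. Integrate the last inequality, with $j=j_l$, against $\eta_l$, and integrate $\mathcal IA_2\leq C_\epsilon A_2$ against $1-\sum\eta_l$. By \eqref{eq:radial}, $\mathcal I$ vanishes near $\partial B_2$. We pass to the limit in $u$ by weak continuity, and then let $\eta_l$ decrease to the indicator function of $E_l$. By Lemma~\ref{lem:fiber}, the measure $\mu^{\sigma_{j-1}}_\psi$ vanishes over the set where $\dim\partial\psi=j$. So the terms with $C_\gamma$ disappear, and \eqref{eq:Ij} gives
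$$
\limsup_{u\to\psi}\mathcal J(\theta,u)\leq C\sqrt\epsilon+C_\epsilon\gamma.
$$
It remains to choose $\gamma$ small.
\end{proof}

\subsection*{(Part V)}
We combine the thresholds by a partition of unity, as in the proof of Ky Fan's minimax inequality \cite{Fa}. Cover $\K$ by finitely many of the open neighborhoods given by Lemma~\ref{lem:threshold}, with thresholds $\theta_l$. Let $\pi_l$ be a subordinate partition of unity on $\K$, and set
$$
\theta_\psi:=\Big(\sum\pi_l(\psi)\,\theta_l^2\Big)^{1/2}.
$$
This is a threshold which depends continuously on $\psi$, uniformly on compact subsets of $TM$. Since $\mathcal J$ is convex in $\theta^2$, the conclusions of Lemma~\ref{lem:threshold} hold for $\psi$ and $\theta_\psi$.

Next we apply Perron's method. Let $\mathcal S_\psi$ be the set of smooth functions $u$ on $M$ with
\begin{equation}\label{eq:sub}
u\leq\ol u,\qquad\nabla^2u>0,\qquad F(\nabla^2u)>\theta_\psi(du)+u-\psi.
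\end{equation}
There is a constant $c_1$ such that $\ul u-c_1\in\mathcal S_\psi$ for all $\psi\in\K$. So $\phi_\psi:=\sup\mathcal S_\psi$ is a finite convex function.

For $\delta>0$ let $\chi$ be a smooth convex function with $\chi(t)=|t|$ for $|t|\geq\delta$. The regularized maximum $w:=\frac{u+v}2+\chi(\frac{u-v}2)-\delta$ of two smooth functions satisfies, at each point and for some $\lambda\in[0,1]$,
\begin{gather*}
\max\{u,v\}-\delta\leq w\leq\lambda u+(1-\lambda)v,\\
dw=\lambda\,du+(1-\lambda)\,dv,\qquad\nabla^2w\geq\lambda\nabla^2u+(1-\lambda)\nabla^2v.
\end{gather*}
Since $F$ is concave and nondecreasing, and $\theta_\psi$ is convex, $w$ satisfies \eqref{eq:sub} wherever $u$ and $v$ do. This has three consequences.

(a) \emph{$\phi_\psi$ is a locally uniform limit of functions $u_k\in\mathcal S_\psi$, with $u_k\geq\ul u-c_1-1$.} Indeed $\phi_\psi$ is continuous, so on a compact set it is uniformly approximated by maxima of finitely many elements of $\mathcal S_\psi$, among which we may include $\ul u-c_1$.

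(b) \emph{$\phi_\psi$ depends continuously on $\psi$ in the uniform metric.} The gradients of the functions in (a) lie, over $B_3$, in a compact set independent of $\psi$. So, given $\delta>0$, we have $u_k-\delta\in\mathcal S_{\psi'}$ whenever $\psi$ and $\psi'$ are sufficiently close. Thus $\phi_{\psi'}\geq\phi_\psi-\delta$, and vice versa.

(c) \emph{If $\phi_\psi(x)<\ol u(x)$, and a smooth function $v$ with $\nabla^2v(x)>0$ touches $\phi_\psi$ locally from below at $x$, then}
\begin{equation}\label{eq:super}
F(\nabla^2v)\leq\theta_\psi(dv)+\phi_\psi-\psi\quad\text{at }x.
\end{equation}
Otherwise, after subtracting a small multiple of the squared distance from $x$ and adding a much smaller constant, $v$ would satisfy \eqref{eq:sub} on a small ball about $x$, with $v(x)>\phi_\psi(x)$ and $v<\phi_\psi$ on the boundary of the ball. For large $k$ and small $\delta$, the regularized maximum of $v$ and $u_k$ would extend by $u_k-\delta$ to an element of $\mathcal S_\psi$ which exceeds $\phi_\psi$ at $x$.

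By (b) and Schauder's theorem, the map $\psi\mapsto\max\{\ul u,\phi_\psi\}$ of $\K$ into itself has a fixed point $\psi$. Write $\theta:=\theta_\psi$ and $\phi:=\phi_\psi$. We claim that $\phi=\psi$. If not, then $\phi<\ul u$ somewhere. For small $t>0$, the function $\phi-(1-t)\ul u$ is proper and bounded below, so it has a minimum at some point $x_t$. As $\ul u$ is bounded below, $\phi(x_t)<\ul u(x_t)$ for small $t$. So $\psi=\ul u$ near $x_t$, which yields $\theta(d\ul u(x_t))<16$. By \eqref{eq:super},
$$
(1-t)F(\nabla^2\ul u)<\theta\big((1-t)\,d\ul u\big)\quad\text{at }x_t.
$$
Thus $x_t\in B_3$, and letting $t\to0$ gives $17\leq16$. So $\phi=\psi$, as claimed.

\subsection*{(Part VI)}
Let $\psi$ and $\theta$ be as above. First we show that
\begin{equation}\label{eq:MA}
\mu^{A_0}_\psi\leq\theta^4\mu^{A_2}_\psi\qquad\text{over }B_2\cap\{\psi<\ol u\}.
\end{equation}
We use the parametrization \eqref{eq:minty}, with $c$ so large that the matrix $Q_{ab}:=c\,\delta_{ab}+\sum_l\Gamma^l_{ab}\xi_l$ is positive definite along $\Lambda_\psi$ over $\ol B_4$. For a smooth convex function $u$ we have $D^2h=(\nabla^2u+Q)^{-1}\leq Q^{-1}$. Passing to the weak limit, we see that the matrix $H:=D^2h$ of $\psi$ satisfies $0\leq H\leq Q^{-1}$ almost everywhere. Take such a point $\zeta$ where $Dh$ is differentiable, and let $(x,\xi):=G_\psi(\zeta)$. For $t>0$ put $N_t:=(H+tI)^{-1}-Q$. Up to a positive factor independent of $i$, the density of $G_\psi^*\omega_{A_i}$ at $\zeta$ is
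$$
a_i:=\lim_{t\to0}A_i(N_t)\det(H+tI).
$$
Here $a_2\geq0$ almost everywhere, and $a_0$ is a positive multiple of $\det(I-QH)$. If $a_0\neq0$, then $H<Q^{-1}$, and so $N_t>0$ for small $t$. A quadratic polynomial with Hessian $H+tI$ touches $h$ locally from above at $\zeta$. By Legendre duality, a smooth function with differential $\xi$ and Riemannian Hessian $N_t$ touches $\psi$ locally from below at $x$. If $\psi(x)<\ol u(x)$, then $F(N_t)\leq\theta(x,\xi)$ by \eqref{eq:super}. So $a_0\leq\theta^4a_2$ by \eqref{eq:A}, which proves \eqref{eq:MA}.

Next suppose that $x\in B_2$, $\psi(x)=\ol u(x)=3a\,d_\Sigma(x)$, and $\xi\in\partial\psi(x)$. If $x\notin\Sigma$, then moving from $x$ toward $\Sigma$ shows that $|\xi|\geq3a$, so $f_0(\xi)=0$. If $x\in\Sigma$, then
\begin{equation}\label{eq:support}
\langle\xi,\exp_x^{-1}x'\rangle\leq\psi(x')\leq0\qquad\text{for all }x'\in\Sigma.
\end{equation}
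So $\xi$ is normal to $\Sigma$, and $\II_\xi\geq0$. On the normal bundle, $|\omega_{A_0}|=|\det\II_\xi|\,d\xi\,dx$. Hence the area formula and \eqref{eq:MA} yield
\begin{equation}\label{eq:upper}
\int_{TB_2}f_0\,d\mu^{A_0}_\psi\leq m_\epsilon\,\G_+(\Sigma)+\int_{TB_2}f_0\theta^4\,d\mu^{A_2}_\psi,
\end{equation}
where $m_\epsilon:=\int_0^\infty f_0((1-t^2)/2)\,t^6\,dt\geq1$.

Finally, Mathai and Quillen \cite{MQ}, see also \cite[Sec.~1.6]{BGV}, showed that the form $e^{-|\xi|^2/2}\sum_{i=0}^3(-1)^i\omega_{A_i}$ is closed. After a dilation of the fibers, so is $e^{ty}\sum(-t)^{-i}\omega_{A_i}$ for each $t>0$. It follows that
$$
\Theta:=\sum_{i=0}^3(-1)^if_i\,\omega_{A_i}
$$
is closed. Indeed, at each point $d\Theta$ is a linear function of $(f_0',f_0,f_1,f_2,f_3)$ which vanishes on the vectors $(t,1,t^{-1},t^{-2},t^{-3})$, and these span $\R^5$. Let $u_k\to\psi$ be as in (a). By \eqref{eq:radial}, for large $k$ and $t$ the linear homotopy between $du_k$ and $t\,d(d_o^2)$ avoids the support of $\Theta$ over $\partial B_2$. Applying Stokes' theorem and letting $t\to\infty$, we see that the integral of $\Theta$ over the graph of $du_k$ equals its integral over $T_oM$. That is,
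$$
m_\epsilon|\Sp^6|=\int_{B_2}\big(f_0A_0-f_1A_1+f_2A_2-f_3A_3\big),
$$
where the integrand is evaluated on $u_k$. By \eqref{eq:sub}, $F(\nabla^2u_k)\geq(1-o(1))\,\theta(du_k)$ on $B_2$. So, by \eqref{eq:A} and the boundedness of $\int_{B_2}(A_1+|A_3|)$,
$$
\int_{B_2}(-f_1A_1-f_3A_3)\leq\int_{B_2}\big(-\alpha f_1\theta^2+\beta f_3\theta^{-2}\big)A_2+o(1).
$$
The term $\int f_0A_0$ is estimated by \eqref{eq:upper} and weak continuity. Altogether,
$$
m_\epsilon|\Sp^6|\leq m_\epsilon\,\G_+(\Sigma)+\limsup_{k\to\infty}\mathcal J(\theta,u_k)\leq m_\epsilon\,\G_+(\Sigma)+C\sqrt\epsilon,
$$
where $C$ does not depend on $\epsilon$. Letting $\epsilon\to0$ completes the proof.

\section{Notes}

\begin{note}\label{note:seven}
The method stops exactly at dimension $7$, and gives no information for $n\geq8$. In dimension $n$, the polynomial $A_2$ has degree $n-4$. So subdifferentials of dimension $j=n-4$ may carry mass, and the constant available for them is $\sqrt{12/5}$. This constant is optimal: the curvature tensor on $\R^4$ with sectional curvature $\omega(X,Y)^2$, where $\omega$ is the standard symplectic form, is Einstein and has $D=0$ in \eqref{eq:L2}. On the other hand, for Lebesgue measure on the unit ball of $\R^j$ and a constant $\ell$, inequality \eqref{eq:face} becomes
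$$
\ell^4-\frac{\sqrt{12/5}}j\,\ell^2+\frac1{j(j+2)}\leq0,
$$
which has a solution only if $j\leq3$. Nonconstant convex functions $\ell\geq0$ do no better, as one sees by averaging $\ell^2$ over rotations.
\end{note}

\begin{note}
The proof counts only those normals which support $\Sigma$ in the sense of \eqref{eq:support}, and it also applies when $\Sigma$ is a finite set. So, for distinct points $x_1,\dots,x_k$ in a Cartan-Hadamard manifold of dimension $n\leq7$, the solid angles of the cones
$$
\big\{\xi\in T_{x_i}M\mid\langle\xi,\exp_{x_i}^{-1}x_l\rangle\leq0\text{ for all }l\big\},\qquad i=1,\dots,k,
$$
add up to at least $|\Sp^{n-1}|$. For $k=3$ this is the classical fact that the angles of a geodesic triangle add up to at most $\pi$.
\end{note}

\end{document}
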